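\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\Sob}{\mathsf H}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Global solutions of the SGN equations]{Global weak solutions and a stability metric for the Serre--Green--Naghdi equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Camassa--Holm equation was derived from the Serre--Green--Naghdi (SGN) equations of shallow water theory. We prove that the SGN equations on the line, without viscosity or surface tension, have a global weak solution for all smooth data of finite energy, regardless of size. The data may also have jumps and dry regions. On an open set carrying all the mass, the solution keeps the spatial smoothness of the data. A regular solution can break down only by reaching the bottom, and we construct one that does. We also prove a Lipschitz estimate between any weak solution and a regular one, in a metric defined through the pseudo-inverse of the mass distribution.
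\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the initial value problem for the Serre--Green--Naghdi (SGN) equations over a flat bottom,
\begin{subequations}\label{sgn}
\begin{align}
h_t+(hu)_x&=0,\label{mass}\\
(hu)_t+(hu^2+p)_x&=0,\label{mom}\\
p&=\tfrac g2h^2-\tfrac13h^3(u_{xt}+uu_{xx}-u_x^2).\label{pres}
\end{align}
\end{subequations}
Here $h$ is the depth, $u$ the horizontal velocity, and $p$ the depth-integrated pressure. We choose units in which the depth at infinity is $1$ and $g=2$. In terms of the vertical velocity $w=-hu_x$ of the surface, \eqref{pres} is the balance law
\begin{equation}\label{vert}
(hw)_t+(huw)_x=3p/h-3h.
\end{equation}
Our solution space $\D$ consists of the pairs $(h,u)$ for which there is an open set $\Omega\subset\R$, the \emph{wet set}, such that $h\in C(\Omega)$, $u\in C^1(\Omega)$, $h>0$ in $\Omega$, $h=0$ outside $\Omega$, and
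\[
E(h,u)=\int_\Omega\big(\tfrac12hu^2+\tfrac16h^3u_x^2\big)dx+\int_\R(h-1)^2dx<\infty .
\]
It contains all smooth data of finite energy, as well as data with jumps and dry regions. The aim is to solve \eqref{sgn} in $\D$ for all times, to identify the singularities, and to measure stability.

The equations go back to Serre \cite{Se} and to Green and Naghdi \cite{GN}. They are the standard model for long waves of large amplitude, and have been justified from the water wave problem \cite{Li,AL}. Local well-posedness is known \cite{Li,Is}, also by way of an ordinary differential equation in Lagrangian variables \cite{In}. To our knowledge there has been no general global existence theorem, for strong or weak solutions, even for small data. The energy controls no derivative of $h$ and does not keep $h$ away from zero, so its control of $u_x$ degenerates too. Surface tension adds $\int h_x^2\,dx$ to the energy, and in that case Guelmame \cite{Gu} constructed global weak solutions for energies small enough to exclude dry points. Bae and Granero-Belinch\'on \cite{BG} proved loss of smoothness when the surface touches the bottom tangentially. We know of no earlier example in which a positive depth reaches zero.

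Far more is known about the Camassa--Holm (CH) equation, which was obtained from \eqref{sgn} as a model for waves moving in one direction \cite{CH,CL}. Its solutions break, and can be continued as global weak solutions \cite{XZ,BC,HR}, unique in the conservative and dissipative classes \cite{BCZ,Gr}. Conservative solutions are Lipschitz stable in suitable metrics \cite{BF,GHR}; see \cite{BCh,CHS} for related metrics for other equations. Carrillo, Grunert, and Holden \cite{CGH} gave an explicit metric of Wasserstein type by composing the unknowns with the pseudo-inverse of a distribution function. That idea is our starting point, and we apply it to the parent system.

For \eqref{sgn} the appropriate distribution is the mass. Let $M$ be a primitive of $h$, and put
\[
Y(\eta)=\sup\{x\mid M(x)<\eta\},\qquad (H,U,W)=(h,u,w)\circ Y .
\]
We call $X=(Y,H,U,W)$ a \emph{state}. In these variables each column of water falls under gravity and is pushed upward by a nonnegative pressure. Weak solutions are specified in Definition~\ref{def:sol}. They solve the equations both in these variables and in the Eulerian ones. The main result is the following.

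\begin{theorem}\label{thm:exist}
For every $(h_0,u_0)\in\D$ there is a weak solution defined for all $t\ge0$. In Eulerian variables it consists of a relatively open set $\Omega\subset[0,\infty)\times\R$, functions $h,u$, and a nonnegative Radon measure $p$ concentrated on $\Omega$, with the following properties.
\begin{enumerate}
\item[(i)] The depth $h$ is positive and continuous on $\Omega$. For every $t$, the pair $(h,u)(t)$ belongs to $\D$, its wet set is the section $\Omega_t$, and its energy is at most $E(h_0,u_0)$.
\item[(ii)] Equations \eqref{mass}, \eqref{mom}, and \eqref{vert}, with $w=-hu_x$ and with the given initial data, hold in the sense of distributions on all of $[0,\infty)\times\R$.
\item[(iii)] Almost every fluid particle has positive depth at all times.
\item[(iv)] If $h_0\in C^k(\Omega_0)$ and $u_0\in C^{k+1}(\Omega_0)$, then $h(t)\in C^k(\Omega_t)$ and $u(t)\in C^{k+1}(\Omega_t)$ for every $t$.
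\end{enumerate}
\end{theorem}

The pressure is allowed to be a measure in order to describe the impact of two bodies of water. We call an element of $\D$, and its state, \emph{regular} if $h,1/h\in L^\infty(\R)$ and $u$ is Lipschitz on $\R$. The next theorem shows that waves do not break at positive depth, as they do for the CH equation, but that singularities do occur.

\begin{theorem}\label{thm:dry}
\textup{(i)} Regular data have a unique maximal regular solution on an interval $[0,T^*)$, and it conserves the energy. If $T^*<\infty$, then $\operatorname{ess\,inf}h(t)\to0$ as $t\to T^*$.

\textup{(ii)} There are regular data with $h_0\in C(\R)$ and $u_0\in C^1(\R)$, both $C^\infty$ away from $x=0$, for which $T^*<\infty$. As $t\to T^*$, the depth near the origin tends to a cusp $c|x|^{\gamma/2}$ with $1<\gamma\le\frac43$.
\end{theorem}

To compare two states we use
\[
d(X_1,X_2)^2=\|U_1-U_2\|^2+\|W_1-W_2\|^2+\|H_1^{1/2}-H_2^{1/2}\|^2+\int_\R\big(\sqrt{dY_1}-\sqrt{dY_2}\big)^2 .
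\]
Here $\|\cdot\|$ is the norm of $L^2(\R)$, and the last term is the squared Hellinger distance between the measures $dY_i$. This is a metric on states, modulo constants added to $Y$.

\begin{theorem}\label{thm:lip}
Let $\bar X$ be a regular solution on $[0,T]$, with $\bar H$, $1/\bar H$, and $|\bar W|$ bounded by $\Lambda$. Every weak solution $X$ satisfies
\[
d(X(t),\bar X(t))\le C\,d(X(0),\bar X(0)),\qquad 0\le t\le T,
\]
where $C$ depends only on $T$, $\Lambda$, and the initial energy of $X$. In particular, a weak solution with regular data equals the regular solution on $[0,T^*)$.
\end{theorem}

Since $Y_t=U$, the Wasserstein distance $\|Y-\bar Y\|$ between the two mass distributions grows by at most $Ct\,d(X(0),\bar X(0))$.

Two questions remain open. Unlike the estimate in \cite{CGH}, Theorem~\ref{thm:lip} requires one solution to be regular, and we do not prove uniqueness after $T^*$. We also do not know whether $T^*$ can be finite for data that are $C^\infty$ everywhere.

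Section~\ref{sec:formal} presents the ideas for smooth solutions. Section~\ref{sec:rig} proves Theorems~\ref{thm:exist} and \ref{thm:dry}(i), Section~\ref{sec:lip} proves Theorem~\ref{thm:lip}, and Section~\ref{sec:ex} contains the example. Some ingredients are classical. These are the Lagrangian description of \eqref{sgn} \cite{MS}, the elliptic equation for the pressure (compare \cite{BMSS}), and the relative energy method \cite{Da}. Pseudo-inverses are used for flows with vacuum in \cite{NS}. Excluding singular trajectories by an integral bound is familiar from the theory of rough flows \cite{ACF}.

The letters $c,C$ denote positive constants whose values may change; their dependence is stated where they are used. We write $\Sob^k$ for the Sobolev spaces on $\R$ and $f_\pm=\max(\pm f,0)$.

\section{Formal ideas: the new variables for smooth solutions}\label{sec:formal}

Let $(h,u)$ be a smooth solution with $h>0$. By \eqref{mass} there is a function $M$ with $M_x=h$ and $M_t=-hu$. Let $Y(t,\cdot)$ be its inverse, and put $P=p\circ Y$. The derivatives $\partial_t$ and $\partial_\eta$ correspond to $\partial_t+u\partial_x$ and $h^{-1}\partial_x$. Hence
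\begin{equation}\label{lag}
Y_t=U,\qquad H_t=W,\qquad U_t=-P_\eta,\qquad W_t=\frac{3P}{H^2}-3,
\end{equation}
subject to the constraints
\begin{equation}\label{con}
Y_\eta=\frac1H,\qquad U_\eta=-\frac W{H^2}.
\end{equation}
Differentiating the second constraint in time gives
\begin{equation}\label{ell}
-P_{\eta\eta}+\frac{3P}{H^4}=\frac{2W^2}{H^3}+\frac3{H^2}.
\end{equation}
The energy becomes $\int(\frac12U^2+\frac16W^2+V(H))\,d\eta$, where $V(H)=H+H^{-1}-2$. The existence proof rests on three observations.

First, \eqref{ell} gives $P\ge0$, so $W\ge W_0-3t$. A column therefore approaches the bottom with bounded speed, and if it arrives, then $\int dt/H$ diverges. By the energy bound this can happen only on a null set of labels $\eta$.

Second, the pressure impulse $J=\int_0^tP\,ds$ is monotone in $t$, and $J_\eta=U_0-U$ is bounded in $L^2$. Thus $J$ is compact. Since $H$ and $W$ solve ordinary differential equations driven by $J$, they inherit this compactness.

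Third, only falling columns feed energy into the horizontal motion, and the amount each can supply is bounded in terms of its initial velocity. This prevents $hu^2$ from concentrating at dry points.

\section{Rigorous construction: global weak solutions}\label{sec:rig}

\subsection{States and solutions}
In general, a state is a quadruple $X=(Y,H,U,W)$ with the following properties. The function $Y$ is nondecreasing and left continuous on $\R$. There is an open set $\A$ with null complement on which $H>0$ and $W$ are continuous, $Y$ and $U$ are $C^1$, and \eqref{con} holds. Finally,
\[
E(X)=\int_\R\big(\tfrac12U^2+\tfrac16W^2+V(H)\big)d\eta+G(\R)<\infty,\qquad G=dY-\frac{d\eta}H .
\]
The measure $G\ge0$ is concentrated on $\R\setminus\A$.

An element of $\D$ gives a state with $\A=M(\Omega)$. The complement of $\A$ is null because $M'=0$ almost everywhere outside $\Omega$. Conversely, a state has $|\{H>2\}|\le2E$, so $Y(\pm\infty)=\pm\infty$, and it defines an element of $\D$ with wet set $Y(\A)$. The map $Y$ pushes $d\eta$ forward to $h\,dx$, the dry set has measure $G(\R)$, and the two energies agree.

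\begin{definition}\label{def:sol}
A weak solution is a jointly measurable family of states $X(t)$, together with a function $J(t,\eta)$, such that the following hold.
\begin{enumerate}
\item[(a)] $J(0,\cdot)=0$, $J$ is nondecreasing in $t$ and locally absolutely continuous in $\eta$, and $U(t)=U_0-J_\eta(t)$.
\item[(b)] For almost every $\eta$ and all $t$, we have $H>0$ and
\[
Y=Y_0+\int_0^tU\,ds,\qquad H=H_0+\int_0^tW\,ds,\qquad W=W_0-3t+3\int_0^t\frac{dJ}{H^2},
\]
where $dJ$ denotes Stieltjes integration in time.
\item[(c)] $E(X(t))\le E(X_0)$ for all $t$.
\item[(d)] The corresponding Eulerian variables satisfy Theorem~\ref{thm:exist}\textup{(ii)}, with
\begin{equation}\label{pdef}
\int\psi\,dp=\int_\R\int\psi(t,Y)\frac{dJ}H\,d\eta .
\end{equation}
\end{enumerate}
\end{definition}

\subsection{A truncated system: regular solutions}
For $0<\eps\le\frac12$, let $\phi=\phi_\eps$ be a smooth convex function on $\R$ that equals $1/s$ for $s\ge\eps$ and is affine for $s\le\eps/2$. Then $\phi>0$ and $\phi'<0$, and both $\phi'$ and $\phi''$ are bounded. Put $V_\eps(s)=s+\phi(s)-2\ge0$. We consider
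\begin{gather}
Y_t=U,\qquad H_t=W,\qquad U_t=-P_\eta,\qquad W_t=-3\phi'(H)P-3,\label{tlag}\\
-P_{\eta\eta}+3\phi'(H)^2P=\phi''(H)W^2-3\phi'(H).\label{tell}
\end{gather}
In this system $H$ may become negative. Let $\B=L^2\cap L^\infty$.

\begin{lemma}\label{lem:trunc}
Let $X_0$ be regular with $H_0\ge\eps$. Then \eqref{tlag}--\eqref{tell} has a unique global solution with $(H-1,W)\in C^1([0,\infty);\B^2)$ and $P-1\in C^1([0,\infty);\Sob^2)$. It satisfies $P\ge0$, $Y_\eta=\phi(H)$, $U_\eta=\phi'(H)W$, and
\[
\int_\R\big(\tfrac12U^2+\tfrac16W^2+V_\eps(H)\big)d\eta=E(X_0).
\]
\end{lemma}

\begin{proof}
With $Q=P-1$ we have $W_t=-3\phi'(H)Q-3V_\eps'(H)$ and
\begin{equation}\label{Qeq}
-Q_{\eta\eta}+3\phi'(H)^2Q=\phi''(H)W^2-3\phi'(H)V_\eps'(H).
\end{equation}
For $(H-1,W)\in\B^2$ the potential $3\phi'(H)^2$ lies between positive constants. Thus $Q\in\Sob^2$ exists and depends smoothly on $(H-1,W)$. We obtain a smooth ordinary differential equation in $\B^2$, and then $U$ and $Y$ by integration.

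The maximum principle for \eqref{tell} gives $P\ge0$. Equation \eqref{tell} also says that $(U_\eta-\phi'(H)W)_t=0$, which yields both constraints. The time derivative of the energy density is $-(UQ)_\eta$, so the energy $E$ is conserved.

Outside the set $\{H>2\}$, whose measure is at most $2E$, the potential is at least $3/16$. Since $\int_{H>2}Q^2\le2E\|Q\|\|Q_\eta\|$, the quadratic form of \eqref{Qeq} is coercive on $\Sob^1$ with a constant depending only on $E$. Also $(V_\eps')^2\le2V_\eps\sup\phi''$, so the right side of \eqref{Qeq} is bounded in $L^1+L^2$. Hence $\|Q\|_{\Sob^1}$ and $\|W_t\|_\B$ are bounded in terms of $\eps$ and $E$, and the solution is global.
\end{proof}

Since $P$ is continuous, we may choose the representative for which the equations for $H$ and $W$ hold at every $\eta$ where the data are defined.

A \emph{regular solution} is a solution of \eqref{lag}--\eqref{ell} with regular data and with the regularity in Lemma~\ref{lem:trunc}, such that $H$ is bounded away from zero on compact time intervals.

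\begin{proof}[Proof of Theorem~\ref{thm:dry}\textup{(i)}]
The original and truncated systems agree while $H\ge\eps$. Lemma~\ref{lem:trunc} therefore gives local existence, uniqueness, and conservation of energy. It also continues the solution past a finite $T^*$, unless $\liminf_{t\to T^*}\inf H(t)=0$. Since $W\ge W_0-3t$, we have $\inf H(s)\le\inf H(t)+C(t-s)$ for $s<t<T^*$. The lower limit is thus a limit.
\end{proof}

\subsection{Estimates independent of the truncation}

\begin{lemma}\label{lem:est}
The solution in Lemma~\ref{lem:trunc} satisfies the following on $[0,T]$, with $C$ depending only on $T$ and an upper bound $E$ for the energy.
\begin{enumerate}
\item[(a)] $W\ge W_0-3t$ and $H\ge H_0+tW_0-\frac32t^2$.
\item[(b)] The impulse $J=\int_0^tP\,ds$ satisfies $0\le J\le C$ and $|J(t,\eta)-J(t,\eta')|\le C|\eta-\eta'|^{1/2}$.
\item[(c)] $\int_0^TP\,(U_\eta)_+\,dt\le C(1+W_0^2)$.
\item[(d)] $\int_0^TP\phi(H)\,dt\le C(1+|W_0|)(1+|W_0|+|W(T)|)$.
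\item[(e)] If $\eps\le r<r_0$ and $L>0$, then
\[
\Big|\Big\{\eta \,\Big|\, H_0\ge r_0,\ |W_0|\le L,\ \min_{[0,T]}H\le r\Big\}\Big|\le\frac{(L+3T)TE}{\int_r^{r_0}V(s)\,ds}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from $P\ge0$. We shall also use
\begin{equation}\label{imp}
\int_0^TP|\phi'(H)|\,dt=\tfrac13\big(W(T)-W_0\big)+T.
\end{equation}

(b) The H\"older bound follows from $J_\eta=U_0-U$. Every unit interval contains a point at which $V(H_0)+W_0^2+W(T)^2+\int_0^TW^2dt\le C$. There $H\le C$ on $[0,T]$, so $|\phi'(H)|\ge c$, and \eqref{imp} bounds $J(T)$. The H\"older bound extends this to the whole interval.

(c) We have $P(U_\eta)_+=\frac13(W_t+3)W_-=W_--\frac16(W_-^2)_t$. Integrate and use (a).

(d) Convexity gives $\phi(H)\le1+(1-H)|\phi'(H)|$, and $1-H\le C(1+|W_0|)$ by (a). Now use (b) and \eqref{imp}.

(e) For a label in this set, $H$ passes from $r_0$ to $r$ while $-H_t\le L+3T$. Therefore $\int_r^{r_0}V\,ds\le(L+3T)\int_0^TV_\eps(H)\,dt$. Integrate in $\eta$.
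\end{proof}

\subsection{Approximation of the data}

\begin{lemma}\label{lem:data}
Let $X_0$ be a state with open set $\A_0$. There are regular states $X_0^n$ with the following properties.
\begin{enumerate}
\item[(a)] On each compact subset of $\A_0$, $(H_0^n,W_0^n)=(H_0,W_0)$ for large $n$, and $Y_0^n\to Y_0$.
\item[(b)] $U_0^n\to U_0$ and $W_0^n\to W_0$ in $L^2$, and $\limsup E(X_0^n)\le E(X_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take increasing finite unions $K_n\subset\A_0$ of compact intervals whose interiors exhaust $\A_0$. Keep $(H_0,U_0,W_0)$ on $K_n$, and set $U=W=0$ elsewhere. On the unbounded components of $\R\setminus K_n$ set $H=1$. On a bounded component $(a,b)$ set
\[
H=\frac{b-a}{Y_0(b)-Y_0(a)}.
\]
This preserves the increment of $Y$. By the Cauchy--Schwarz inequality, $(b-a)H\le\int_a^bH_0\,d\eta$, so the energy does not increase.

It remains to remove the finitely many jumps of $U$. Next to each jump take an interval of length $\sigma$ outside $K_n$. On it, interpolate $U$ linearly and set $H=\sigma^{1/2}$ and $W=-\sigma U_\eta$. Then $U_\eta=-W/H^2$. For fixed $n$, the changes in the energy, in $1/H$ in $L^1$, and in $U,W$ in $L^2$ are $O(\sigma^{1/2})$. Choose $\sigma$ so that they are less than $1/n$. Finally, let $Y_0^n$ be the primitive of $1/H$ that agrees with $Y_0$ at a fixed point of $K_1$.
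\end{proof}

\subsection{The limit: almost every particle stays wet}\label{sec:limit}
Take any sequence with the properties in Lemma~\ref{lem:data}, and choose $\eps_n\to0$ with $\eps_n\le\inf H_0^n$. Let $X^n$ be the truncated solutions and $J^n$ their impulses. Apply Helly's theorem at rational $\eta$ and use Lemma~\ref{lem:est}(b). Along a subsequence,
\[
J^n(t,\eta)\to J(t,\eta)\quad\text{for all }(t,\eta),
\]
locally uniformly in $\eta$. The limit satisfies Lemma~\ref{lem:est}(b). For every $t$, we obtain $U^n(t)\rightharpoonup U(t):=U_0-J_\eta(t)$ in $L^2$.

To remove the time derivative of $J$ from the equations, put $Z=W-3J/H^2$. While $H^n\ge\eps_n$, the triple $(H^n,Z^n,J^n)$ satisfies
\begin{equation}\label{ode}
H_t=Z+\frac{3J}{H^2},\qquad Z_t=-3+\frac{6J}{H^3}\Big(Z+\frac{3J}{H^2}\Big).
\end{equation}
For $\eta\in\A_0$, solve \eqref{ode} in the half-plane $H>0$, with the limit coefficient $J(\cdot,\eta)$ and initial value $(H_0,W_0)(\eta)$. Let $[0,\tau(\eta))$ be the maximal interval of existence, and define
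\[
W=Z+3J/H^2,\qquad \A_t=\{\eta\in\A_0\mid\tau(\eta)>t\}.
\]
Integration by parts gives the formula for $W$ in Definition~\ref{def:sol}(b).

\begin{lemma}\label{lem:wet}
The set $\{(t,\eta)\mid\eta\in\A_t\}$ is relatively open in $[0,\infty)\times\R$, and $H,Z$ are continuous on it. If $K\subset\A_T$ is compact, then $(H^n,Z^n)\to(H,Z)$ uniformly on $[0,T]\times K$. Moreover, $\tau=\infty$ almost everywhere.
\end{lemma}

\begin{proof}
The right side of \eqref{ode} is smooth in $(H,Z,J)$ for $H>0$. By Gronwall's lemma, a solution on $[0,T]$ persists, and changes little in the uniform norm, under small changes of the initial value and changes of $J$ that are bounded and small in $L^1(0,T)$. Now the data are continuous on $\A_0$, $J$ is H\"older continuous in $\eta$, and $\sup_K\int_0^T|J^n-J|\,dt\to0$. For large $n$ the perturbed solutions stay above $\eps_n$, so they equal $(H^n,Z^n)$. This proves the first two assertions.

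Suppose that $\tau(\eta)\le T$. Then $\liminf_{t\to\tau}H=0$, because \eqref{ode} has linear growth when $H$ is bounded away from zero. For each $r>0$, it follows that $\min_{[0,T]}H^n(\cdot,\eta)\le r$ for all large $n$. Let $K\subset\A_0$ be compact, with $H_0\ge r_0>0$ and $|W_0|\le L$ on $K$. Fatou's lemma and Lemma~\ref{lem:est}(e) give
\[
|K\cap\{\tau\le T\}|\le\frac{(L+3T)T\,E(X_0)}{\int_r^{r_0}V(s)\,ds}.
\]
The denominator diverges as $r\to0$, which proves the last assertion.
\end{proof}

Let $K\subset\A_T$ be a compact interval. For large $n$, the functions $U^n_\eta=-W^n/(H^n)^2$ are uniformly bounded on $[0,T]\times K$, and they converge for each $t$. Together with the $L^2$ bound, this shows that $U^n$ is uniformly bounded there and that $U^n(t)\to U(t)$ uniformly on $K$. Consequently
\[
Y^n\to Y:=Y_0+\int_0^tU\,ds\quad\text{uniformly on }[0,T]\times K,
\]
and \eqref{con} holds on $\A_t$. We extend the nondecreasing function $Y(t,\cdot)$ to $\R$ by left continuity.

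For $a<b$ in $\A_t$ we have
\[
\int_a^bV_{\eps_n}(H^n)\,d\eta=\int_a^b(H^n-2)\,d\eta+Y^n(t,b)-Y^n(t,a).
\]
The lower bound $H^n\ge-t|W_0^n|-\frac32t^2$ converges in $L^1(a,b)$. By Fatou's lemma, the lower limit of the right side is therefore at least $\int_a^bV(H)\,d\eta+G([a,b])$. The kinetic terms are lower semicontinuous too. Hence $X(t)$ is a state with $E(X(t))\le E(X_0)$, and Definition~\ref{def:sol}(a)--(c) holds.

\begin{lemma}\label{lem:strong}
If $a<b$ belong to $\A_T$, then $U^n\to U$ in $L^2((0,T)\times(a,b))$.
\end{lemma}

\begin{proof}
We already have convergence almost everywhere, so it suffices to prove uniform integrability of $(U^n)^2$. Let $K\subset\A_T\cap[a,b]$ be compact and contain $a$ and $b$. Choose $k$ with $|U^n|<k$ on $[0,T]\times K$ for large $n$, and put $\beta(s)=\frac12(|s|-k)_+^2$. Integration by parts produces no boundary terms, and gives
\[
\frac d{dt}\int_a^b\beta(U^n)\,d\eta=\int_a^bP^n\beta''(U^n)U^n_\eta\,d\eta\le\int_{[a,b]\setminus K}P^n(U^n_\eta)_+\,d\eta .
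\]
By Lemma~\ref{lem:est}(c),
\[
\sup_{t\le T}\int_a^b\beta(U^n)\,d\eta\le C\int_{[a,b]\setminus K}\big(1+(U_0^n)^2+(W_0^n)^2\big)d\eta .
\]
Since $\A_T$ has full measure and the data converge in $L^2$, the choice of $K$ makes the right side as small as we wish. Finally, $s^2\le8\beta(s)$ for $|s|\ge2k$.
\end{proof}

\subsection{Return to Eulerian variables}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
On the open set of Lemma~\ref{lem:wet}, $Y$ is continuous and strictly increasing in $\eta$. Thus $(t,\eta)\mapsto(t,Y)$ is a homeomorphism onto a relatively open set $\Omega$. Define $(h,u,w)(t,Y)=(H,U,W)$ on $\Omega$, and extend these functions by zero. This gives (i) and (iii).

Let $\varphi\in C_c^\infty([0,T)\times\R)$. Since $\phi(H^n)\ge\frac12$ outside a set of bounded measure,
\[
Y^n(t,\eta)-Y^n(t,\eta')\ge\tfrac12(\eta-\eta')-C\qquad\text{for }\eta>\eta'.
\]
Also $Y^n$ is bounded at any fixed label in $\A_T$. Hence there are $a,b\in\A_T$ such that $\varphi(t,Y^n)$ and $\Phi=\varphi(t,Y)$ vanish for $\eta\notin(a,b)$.

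Define $p$ by \eqref{pdef}. It is concentrated on $\Omega$. Both $p$ and $p/h$ are locally finite, since $J$ is bounded and $\int_0^TH^{-2}dJ=\frac13(W(T)-W_0)+T$. For almost every $\eta$,
\[
\int_0^T\Phi_t\,dt+\Phi(0)=0,\qquad
\int_0^T(W\Phi_t-3\Phi)\,dt+3\int_0^T\frac{\Phi\,dJ}{H^2}+W_0\Phi(0)=0 .
\]
Here $\Phi_t=(\varphi_t+u\varphi_x)(t,Y)$. Integrating with respect to $d\eta=h\,dx$, we obtain the weak forms of \eqref{mass} and \eqref{vert}.

For \eqref{mom}, we test $U^n_t=-P^n_\eta$ with $\varphi(t,Y^n)$:
\[
\int_a^b\Big[\int_0^TU^n(\varphi_t+U^n\varphi_x)\,dt+\int_0^T\varphi_x\,\phi_{\eps_n}(H^n)\,dJ^n+U_0^n\varphi(0,Y_0^n)\Big]d\eta=0,
\]
with the derivatives of $\varphi$ evaluated at $(t,Y^n)$. The first term converges by Lemma~\ref{lem:strong}, and the third by Lemma~\ref{lem:data}. For $\eta\in\A_T$, the second converges to $\int_0^T\varphi_x(t,Y)H^{-1}dJ$, because the integrands converge uniformly and the monotone functions $J^n$ converge pointwise. It is uniformly integrable in $\eta$ by Lemma~\ref{lem:est}(d), since $W_0^n$ converges in $L^2$ and $W^n(T)$ is bounded in $L^2$. Vitali's theorem gives \eqref{mom}. This proves (ii).

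Under the assumptions of (iv), $H_0$ and $W_0$ are $C^k$ on $\A_0$. Suppose that $H$ and $W$ are $C^j$ in $\eta$ for some $j<k$, with derivatives locally bounded in $(t,\eta)$. This is true for $j=0$. Since
\[
J_{\eta\eta}=W/H^2-W_0/H_0^2,
\]
the function $J$ is $C^{j+2}$ in the same sense. Differentiable dependence on parameters in \eqref{ode} shows that $H$, $Z$, and $W$ are $C^{j+1}$. By induction they are $C^k$. By \eqref{con}, $Y$ and $U$ are $C^{k+1}$, and (iv) follows.
\end{proof}

For regular data we may take $X_0^n=X_0$. This shows that regular solutions are weak solutions.

\section{The Lipschitz estimate in the new variables}\label{sec:lip}

Let $X$ and $\bar X$ be as in Theorem~\ref{thm:lip}. Constants depend only on $T$, $\Lambda$, and $E(X(0))$. The maximum principle, applied to \eqref{ell} and to its time derivative, gives
\begin{equation}\label{Pbar}
c\le\bar P\le C,\qquad |\bar P_t|+|\bar W_t|\le C.
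\end{equation}
The proof of Lemma~\ref{lem:est}(b) applies to every weak solution, so $0\le J\le C$. Put
\[
D=H-\bar H,\qquad F=W-\bar W,\qquad N=J-\bar J,\qquad
B=\frac1H-\frac1{\bar H}+\frac D{\bar H^2}=\frac{D^2}{H\bar H^2}.
\]
Along almost every particle,
\begin{equation}\label{dF}
D_t=F,\qquad \tfrac13\,dF=H^{-2}dJ-\bar H^{-2}\bar P\,dt .
\end{equation}
The relative energy is
\[
\E(t)=\int_\R\big(\tfrac12(U-\bar U)^2+\tfrac16F^2+\bar PB\big)d\eta+\int_\R\bar P\,dG .
\]
Since $G$ is singular, the Hellinger term in $d^2$ equals $\|H^{-1/2}-\bar H^{-1/2}\|^2+G(\R)$. Both $B$ and $(H^{1/2}-\bar H^{1/2})^2+(H^{-1/2}-\bar H^{-1/2})^2$ are comparable to $(H^{1/2}-\bar H^{1/2})^2(1+H^{-1})$. Therefore
\begin{equation}\label{equiv}
c\,d(X,\bar X)^2\le\E\le C\,d(X,\bar X)^2,
\end{equation}
and $\E$ is bounded on $[0,T]$.

The depth $H$ need not be bounded. We therefore sort the particles by the size of
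\[
\omega(t,\eta)=\min\big(|D(0)|,|D(0)|^{1/2}\big)+\int_0^t|F|\,ds .
\]
If $\omega\le1$, then $|D|\le\omega$ on $[0,t]$. If $\omega>1$, then $|D|\le\omega^2$ on $[0,t]$. In both cases
\begin{equation}\label{om}
\omega^2\le C\Big(B(0)+\int_0^tF^2ds\Big).
\end{equation}

\begin{lemma}\label{lem:rel}
For $0\le t\le T$,
\[
\E(t)\le\E(0)+C\int_0^t\E\,ds+\int_\R R\,d\eta,
\]
where
\[
R=\int_0^t\bar W\big(\bar H^{-2}-H^{-2}\big)dJ-2\int_0^t\frac{\bar W\bar PD}{\bar H^3}\,ds .
\]
\end{lemma}

\begin{proof}
We first show that $N(t)$ is bounded in $\Sob^1$. By \eqref{dF},
\[
dN=\tfrac13H^2dF+(H^2\bar H^{-2}-1)\bar P\,dt .
\]
If $\omega\le1$, integration by parts gives $|N(t)|\le C(|F(t)|+|F(0)|+\omega+\int_0^tF^2ds)$. If $\omega>1$, the same bound holds because $N$ is bounded. Thus $N(t)$ is bounded in $L^\infty\cap(L^1+L^2)\subset L^2$. Its derivative $N_\eta=(U_0-\bar U_0)-(U-\bar U)$ is also bounded in $L^2$.

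Let $\bar Q=\bar P-1$. We have the identities
\[
B=V(H)-V(\bar H)-V'(\bar H)D,\qquad B\,d\eta+dG=d(Y-\bar Y)+\bar H^{-2}D\,d\eta .
\]
Expanding the squares, we get $\E=E(X)-E(\bar X)+I_1+I_2$, where
\[
I_1=\int\bar Q\,d(Y-\bar Y)-\int\bar U(U-\bar U)\,d\eta,\qquad I_2=\frac13\int(\bar W_tD-\bar WF)\,d\eta .
\]
These integrals converge absolutely. Indeed, $D\in L^1+L^2$, and $d(Y-\bar Y)$ is the sum of an $L^2$ function and a finite measure.

The map $t\mapsto d(Y-\bar Y)$ is Lipschitz into $\Sob^{-1}$, with derivative $(U-\bar U)_\eta$, and $\bar Q\in C^1([0,T];\Sob^2)$. Using $\bar U_t=-\bar Q_\eta$ and the formula for $N_\eta$, we find
\begin{align*}
I_1\Big|_0^t&=\int_0^t\!\!\int\bar P_t\,d(Y-\bar Y)\,ds-\int\Big(\bar U_\eta(t)N(t)-\int_0^t\bar U_{\eta t}N\,ds\Big)d\eta\\
&=\int_0^t\!\!\int\bar P_t\,d(Y-\bar Y)\,ds+\int\Big(\int_0^t\frac{\bar W}{\bar H^2}\,dN\Big)d\eta .
\end{align*}
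Since $\frac13\bar W_{tt}=\bar P_t\bar H^{-2}-2\bar P\bar W\bar H^{-3}$, we also have
\[
I_2\Big|_0^t=\int\Big(\int_0^t\Big(\frac{\bar P_t}{\bar H^2}-\frac{2\bar P\bar W}{\bar H^3}\Big)D\,ds-\frac13\int_0^t\bar W\,dF\Big)d\eta .
\]
By \eqref{dF}, the sum is $\int_0^t\int\bar P_t\,(B\,d\eta+dG)\,ds+\int R\,d\eta$. The lemma follows from \eqref{Pbar} and the energy inequality.
\end{proof}

\begin{lemma}\label{lem:R}
For almost every $\eta$,
\[
|R|\le\tfrac1{12}F(t)^2+C\Big(B(0)+F(0)^2+\int_0^tF^2ds\Big).
\]
\end{lemma}

\begin{proof}
Suppose that $\omega\le1$. By \eqref{dF},
\[
R=\frac13\int_0^t\Gamma\,dF+\int_0^t\frac{\bar W\bar PD^2}{\bar H^4}\,ds,\qquad\Gamma=\frac{\bar WD(2\bar H+D)}{\bar H^2}.
\]
Here $|\Gamma|\le C\omega$ and $|\Gamma_t|\le C(\omega+|F|)$. Integration by parts gives
\begin{equation}\label{Rb}
|R|\le C\Big(\omega|F(t)|+\omega|F(0)|+\omega^2+\int_0^tF^2ds\Big).
\end{equation}
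Suppose that $\omega>1$. By \eqref{dF}, $\int_0^tH^{-2}dJ\le|F(t)|+|F(0)|+C$. Since $J$ is nondecreasing and bounded, the definition of $R$ gives $|R|\le C(1+|F(t)|+|F(0)|+\omega^2)$. Thus \eqref{Rb} holds again. Young's inequality and \eqref{om} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
The two lemmas give $\frac12\E(t)\le C\E(0)+C\int_0^t\E\,ds$. Apply Gronwall's lemma and \eqref{equiv}.
\end{proof}

\section{The cusped notch example}\label{sec:ex}

We start from water at rest, with a notch that reaches the bottom. We show that the notch fills at once, and then reverse time.

Let $\frac13<\nu\le\frac25$ and $\gamma=2\nu/(1-\nu)\in(1,\frac43]$. Let $H_*$ be even and smooth away from the origin, with
\[
H_*=|\eta|^\nu\ \text{ for }|\eta|\le1,\qquad 1\le H_*\le2\ \text{ for }|\eta|\ge1,\qquad H_*=1\ \text{ for }|\eta|\ge2 .
\]
In Eulerian variables the depth near the origin is $((1-\nu)|x|)^{\gamma/2}$. For $0<\delta<1$, consider the regular solution with
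\[
H_0=\max(H_*,\delta),\qquad U_0=W_0=0,\qquad Y_0(0)=0 .
\]
In this section $c$, $C$, and $t_1$ are independent of both $\delta$ and $\nu$.

\begin{lemma}\label{lem:notch}
There is $t_1\in(0,\frac12)$ such that this solution exists on $[0,t_1]$. With $\sigma=\max(t,H_0(\eta)^{1/\gamma})$, it satisfies
\[
H\ge c\,\sigma^\gamma,\qquad J\le C\sigma^{3\gamma-1},\qquad J(t,0)\ge c\,t^{3\gamma-1},\qquad|W|\le\frac C{\gamma-1}\,\sigma^{\gamma-1}.
\]
\end{lemma}

\begin{proof}
The function $S=\int_0^tJ\,ds$ is even in $\eta$, and
\[
S_\eta=Y_0-Y,\qquad S_{\eta\eta}=\frac1{H_0}-\frac1H .
\]
The function
\begin{equation}\label{hat}
\hat H=H+\tfrac32t^2=H_0+3\int_0^t(t-s)\frac P{H^2}\,ds\end{equation}
is nondecreasing in $t$. We first assume that $H\ge\frac12H_0$ on $[0,t]$, where $t\le2t_1$, and improve this bound.

\emph{Step 1: The displacement.} Let $k(t)$ be the kinetic energy. Take $\psi\in C_c^\infty$ with $0\le\psi\le1$ and $\psi=1$ on $[-2,2]$. Conservation of energy gives
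\[
k(t)\le\int\psi\,(V(H_0)-V(H))=\int\psi'(Y-Y_0)-\int\psi\,(H-H_0)\le C\int_0^t\sqrt k\,ds .
\]
Hence $k\le Ct^2$ and $\|S_\eta\|\le Ct^2$. By \eqref{hat}, $S_{\eta\eta}\ge-3t^2H_0^{-2}$, and $\int_0^2H_0^{-2}\le C$. Moreover $S_\eta(t,0)=0$, and $|S_\eta|\le Ct^2$ at some point of $[1,2]$. It follows that
\begin{equation}\label{S2}
\int_0^1|S_{\eta\eta}|\,d\eta\le Ct^2,\qquad |S(t,\eta)-S(t,0)|\le Ct^2|\eta|\quad\text{for }|\eta|\le1 .
\end{equation}

\emph{Step 2: A lower bound for $S(t,0)$.} On $[1,3]$ we have $H\ge\frac12$, so $-P_{\eta\eta}+48P\ge3H^{-2}$. Since $P\ge0$ and $\int_1^3H\le C$, comparison with the Dirichlet problem gives $P(\cdot,2)\ge c$. Thus $S(t,2)\ge ct^2$.

By \eqref{hat}, $H-H_0\le12S/H_0^2$. Therefore
\[
S_{\eta\eta}\le C\min(\eta^{-\nu},\eta^{-4\nu}S)\quad\text{on }(0,2].
\]
Let $\kappa(\eta)=\max_{[0,\eta]}S_\eta$, and let $0<m\le1$. For $m\le\eta\le2$,
\[
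\kappa(\eta)\le Cm^{1-\nu}+C\int_m^\eta r^{-4\nu}\big(S(t,0)+r\kappa(r)\big)dr .
\]
Since $\frac43<4\nu\le\frac85$, Gronwall's lemma gives
\[
ct^2\le S(t,2)\le S(t,0)+2\kappa(2)\le C\big(m^{1-\nu}+m^{1-4\nu}S(t,0)\big).
\]
Choosing $m^{1-\nu}$ to be a small multiple of $t^2$, we obtain
\[
\lambda:=S(t,0)^{1/3}\ge ct^\gamma .
\]
As $J(t,0)\ge S(t,0)/t$, this also gives the lower bound for $J(t,0)$.

\emph{Step 3: A lower bound for $H$.} Since $H(s)\le\hat H(t)$ for $s\le t$, \eqref{hat} gives $\hat H^3\ge3S$. By \eqref{S2},
\[
\hat H\ge\lambda\quad\text{for }|\eta|\le\min(1,c\lambda^3t^{-2}).
\]
For all other $\eta$ we have $H_0\ge ct^{\nu(3\gamma-2)}\ge ct^\gamma$. So $\hat H\ge\max(H_0,ct^\gamma)$ everywhere. Since $\gamma\le\frac43$, a small $t_1$ ensures
\[
H\ge\tfrac34\hat H\ge\tfrac34\max(H_0,ct^\gamma).
\]
By continuity and Theorem~\ref{thm:dry}(i), the solution exists on $[0,2t_1]$ and all the preceding bounds hold there.

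\emph{Step 4: Upper bounds.} Suppose that $\lambda\ge2\delta$, and let
\[
m=\min\big(1,\ c\lambda^3t^{-2},\ (\lambda/2)^{1/\nu}\big).
\]
On $[0,m]$ we have $H_0\le\frac12\lambda$ and $H\ge\frac34\lambda$, so $S_{\eta\eta}\ge\frac2{3\lambda}$. By \eqref{S2}, $m\le C\lambda t^2$. Since $\lambda\le C$ by Lemma~\ref{lem:est}(b), the case $m=1$ is excluded for small $t_1$. The other two cases give $\lambda\le Ct^\gamma$. In general, then, $\lambda\le C\max(\delta,t^\gamma)$.

If $H_0(\eta)^{1/\gamma}\le t\le t_1$, then $\delta\le t^\gamma$ and $|\eta|\le t^{\gamma/\nu}=t^{\gamma+2}$. By \eqref{S2},
\[
J(t,\eta)\le S(2t,\eta)/t\le Ct^{3\gamma-1}.
\]
The stated bound for $J$ follows, because $J$ is monotone and bounded. Finally, $|W|\le3t+3\int_0^tH^{-2}dJ$. The interval $[0,\min(t,H_0^{1/\gamma})]$ contributes at most $C\sigma^{\gamma-1}$ to this integral, and each later dyadic interval $[s,2s]$ contributes at most $Cs^{\gamma-1}$. Summation gives the bound for $W$.
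\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dry}\textup{(ii)}]
Let $\delta=\delta_n\to0$, and apply Section~\ref{sec:limit} with $\eps_n=\delta_n/2$. The truncation is inactive on $[0,t_1]$. The limit $X$ has initial depth $H_*$, and it satisfies the bounds of Lemma~\ref{lem:notch} with $H_0=H_*$. In particular, $\A_t=\R\setminus\{0\}$ for $t\le t_1$.

On each interval $[t_0,t_1]$ with $t_0>0$, the functions $H^n$, $1/H^n$, and $W^n$ are uniformly bounded. Hence $Y^n$ and $U^n$ are uniformly Lipschitz in $\eta$, and the state $X(t)$ is regular. By \eqref{Qeq}, $P^n-1$ is bounded in $\Sob^2$. For each $t$ it converges locally uniformly to $P-1$, where $P$ is the unique solution of \eqref{ell} with the limit coefficients. Thus $J_t=P$, and $X$ is a regular solution on $[t_0,t_1]$. It follows that
\[
(Y,H,-U,-W)(t_1-t)
\]
is a regular solution on $[0,t_1)$. Its depth tends to $H_*$ uniformly, so $T^*=t_1$. By Theorem~\ref{thm:exist}(iv), its initial data are $C^\infty$ away from the origin.

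It remains to show that $H(t_1,\eta)$ and $W(t_1,\eta)$ have limits as $\eta\to0$, if $\gamma$ is close to $1$. By the Arzel\`a--Ascoli theorem, the functions $H(\cdot,\eta)$ are precompact in $C^1_{\rm loc}((0,t_1])$. Every limit $f$ as $\eta\to0$ is positive and satisfies
\begin{equation}\label{tip}
f''=3P(t,0)f^{-2}-3,\qquad f(0+)=f'(0+)=0 .
\end{equation}
So it suffices to prove uniqueness for \eqref{tip}.

The function $v=f'+3t$ is increasing and $f\le tv$. Hence $(v^3)'\ge9P(t,0)/t^2$. Integration by parts and the bounds for $J(t,0)$ give
\[
v^3\ge18\int_0^ts^{-3}J(s,0)\,ds\ge\frac{c\,t^{3\gamma-3}}{\gamma-1}.
\]
For $\gamma$ close to $1$, it follows that $f\ge c(\gamma-1)^{-1/3}t^\gamma$. The difference $z$ of two solutions of \eqref{tip} therefore satisfies
\[
z''=-qz,\qquad 0\le q\le C(\gamma-1)t^{-3\gamma}P(t,0).
\]
The upper bound for $J(t,0)$ gives $\int_t^{t_1}q\,ds\le\theta/t$ with $\theta=C(\gamma-1)$. Fix $\gamma$ so that $\theta<\frac14$.

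Between two zeros of $z$, integration by parts and Hardy's inequality give
\[
\int z'^2\,dt=\int qz^2\,dt\le2\theta\int\frac{|zz'|}t\,dt\le4\theta\int z'^2\,dt .
\]
Thus a nontrivial $z$ has at most one zero in $(0,t_1]$. Near $t=0$ the function $|z|$ is then positive and concave, which contradicts $z(0+)=z'(0+)=0$. Hence $z=0$.

The functions $H(t_1,\cdot)$ and $W(t_1,\cdot)$ are therefore continuous. Since $u$ is Lipschitz and $u_x=-w/h$, the data of the reversed solution satisfy $h_0\in C(\R)$ and $u_0\in C^1(\R)$.
\end{proof}

\end{document}
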